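\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ho}{\widehat\omega}
\newcommand{\uq}{\underline q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}

\title[Sharp lifespan of small solutions]{Sharp lifespan of small solutions to a general class of quasilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting lifespan of small solutions to
$g^{\alpha\beta}(u,\p u)\p_\alpha\p_\beta u=h^{\alpha\beta}(u,\p u)\p_\alpha u\,\p_\beta u$
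in two and three space dimensions. For every equation of this form and all smooth compactly supported data, the slow time during which the solution stays in a fixed small ball of $C^2$ converges to the blow-up time of H\"ormander's asymptotic equation. No symmetry, nondegeneracy, or relation between the quasilinear and semilinear terms is assumed. The asymptotic equation couples Burgers steepening to a generalized Hunter--Saxton equation whose parameter is an arbitrary real number depending on the direction, so shock formation, gradient blow-up, and amplitude blow-up all occur. We treat them together by a partial Legendre transform, which linearizes the asymptotic equation. Under sign conditions on the coefficients, we show that the full lifespan of the smooth solution has the same limit. Without further conditions, this stronger statement is false.
\end{abstract}

\maketitle
\tableofcontents

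\section{Introduction}

Small solutions of a nonlinear wave equation in two or three space dimensions behave like free waves for a long time, after which the quadratic terms become visible near the light cone. H\"ormander \cite{H87,H97} described this stage by an asymptotic equation in one space variable. For coefficients depending only on the gradient, John \cite{J87} and H\"ormander proved that the solution lives asymptotically at least as long as the solution of the asymptotic equation. The converse problem is to show that a singularity of the asymptotic equation forces the solution to break down.

Without symmetry, the converse has been established for shock-forming equations whose semilinear terms are absent or have a special structure, and for one family in divergence form under a nondegeneracy condition on the data. In a general equation, the quasilinear terms compress or spread the characteristics while the semilinear terms drive a Riccati equation along them. Their competition changes both the time and the nature of the singularity. In this paper we solve the converse problem with both kinds of terms present, in any proportion and for all data.

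\subsection{A class of wave equations and their asymptotic equations}

Let $n\in\{2,3\}$. We consider
\begin{equation}\label{eq:main}
g^{\alpha\beta}(u,\p u)\p_\alpha\p_\beta u=h^{\alpha\beta}(u,\p u)\p_\alpha u\,\p_\beta u,\qquad (u,\p_tu)|_{t=0}=\eps(u_0,u_1),
\end{equation}
on $\R^{1+n}$. The symmetric matrices $g,h$ are smooth on an open set containing the origin, and $g(0,0)=g_0:=\operatorname{diag}(-1,1,\dots,1)$. We regard them as bilinear forms on covectors. The data are smooth and supported in $\{|x|\le R_0\}$. Smooth solutions vanish for $|x|\ge t+R_0$; see \cite[Section 6.4]{H97}.

Write $x=r\omega$, $q=r-t$, $\ho=(-1,\omega)$, and $\nu=(n-1)/2$. The slow time is
\[
s=s_\eps(t):=\begin{cases}2\eps\sqrt t,&n=2,\\ \eps\log t,&n=3,\end{cases}\qquad\qquad \lambda:=\frac{ds}{dt}=\eps t^{-\nu},
\]
and $t_\eps$ denotes the inverse of $s_\eps$. Define polynomials $a,b,c$ on the sphere by
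\[
g(u,v\ho)(\ho,\ho)=2a(\omega)u+2b(\omega)v+O(u^2+v^2),\qquad h(0,0)(\ho,\ho)=2c(\omega).
\]
The ansatz $u=\eps r^{-\nu}U(s,q,\omega)$ leads to the asymptotic equation
\begin{equation}\label{eq:asym}
U_{sq}+(aU+bU_q)U_{qq}=cU_q^2,\qquad U|_{s=0}=U_0,\qquad U=0\ \text{ for }q\ge R_0,
\end{equation}
where $U_0$ is the Friedlander radiation field of $(u_0,u_1)$. We denote the lifespan of its smooth solution by $\tau_*\in(0,\infty]$. An explicit formula is given in \eqref{eq:tau}.

\subsection{Main results}

Let $T_\eps$ be the supremum of the times $T$ for which \eqref{eq:main} has a solution in $C^\infty([0,T]\times\R^n)$. For $j\in\{0,2\}$ and $\delta>0$, define $T^j_\eps(\delta)$ in the same way, with the additional requirement $\sum_{|\alpha|\le j}|\p^\alpha u|<\delta$. Thus $T^2_\eps(\delta)\le T^0_\eps(\delta)\le T_\eps$. The threshold $\delta$ is held fixed as $\eps\to0$.

\begin{theorem}\label{thm:main}
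For every equation \eqref{eq:main} and all $u_0,u_1\in C_c^\infty(\R^n)$, there is $\delta_0>0$ such that
\[
\lim_{\eps\to0}s_\eps\bigl(T^2_\eps(\delta)\bigr)=\tau_*\qquad\text{for all }0<\delta\le\delta_0.
\]
\end{theorem}

Our second result gives conditions under which the threshold can be weakened or removed.

\begin{theorem}\label{thm:blowup}
Let $u_0,u_1\in C_c^\infty(\R^n)$.
\begin{enumerate}[(i)]
\item If $b\not\equiv0$ and $ac\le0$ on the sphere, then $s_\eps(T_\eps)\to\tau_*$.
\item If $g,h$ depend on $u$ alone and $ac<0$ wherever $c\ne0$, then $s_\eps(T_\eps)\to\tau_*$.
\item If $g,h$ depend on $u$ alone and $a\neq0$ wherever $c\ne0$, then $s_\eps(T^0_\eps(\delta))\to\tau_*$ for all sufficiently small $\delta>0$.
\end{enumerate}
\end{theorem}

For \eqref{eq:main}, the weak null condition of Lindblad and Rodnianski \cite{LR} reads $b\equiv c\equiv0$. If it fails, no nonzero choice of data escapes breakdown.

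\begin{corollary}\label{cor:weaknull}
Let $(u_0,u_1)\not\equiv0$. Then $\tau_*<\infty$ if and only if $(b,c)\not\equiv(0,0)$. In that case, for all small $\eps$, problem \eqref{eq:main} has no global smooth solution with $C^2$ norm less than $\delta_0$.
\end{corollary}

The results cover the following models. Here $\Box=-\p_t^2+\Delta$.
\begin{enumerate}[(i)]
\item Consider $u_{tt}=C(u)^2\Delta u+\vartheta\, C(u)C'(u)|\nabla u|^2$, with $C(0)=1$, $C'(0)\ne0$, and $\vartheta\ne0$. The value $\vartheta=1$ gives the variational wave equation, and $\vartheta=2$ gives the divergence form. Here $a/c=-2/\vartheta$ and $\tau_*=2/\max(-\vartheta C'(0)\p_qU_0)$. Theorem~\ref{thm:blowup}(ii) applies for every $\vartheta>0$, and Theorem~\ref{thm:blowup}(iii) for every $\vartheta<0$.
\item The equation $\Box u+(\alpha_1u+\alpha_2u_t)\Delta u=u_t^2$ contains all three interactions. Theorem~\ref{thm:main} applies for all $\alpha_1,\alpha_2$. Theorem~\ref{thm:blowup} gives the limit of the full lifespan when $\alpha_1\le0$ and $(\alpha_1,\alpha_2)\ne(0,0)$.
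\end{enumerate}

\begin{remark}[The role of the threshold]\label{rem:threshold}
Theorem~\ref{thm:main} is false with $T_\eps$ in place of $T_\eps^2(\delta)$. Take $n=2$ and $\Box u=f(u_t)$, where $f\in C_c^\infty(\R)$ and $f(v)=v^2$ near $0$. Then $c=1/2$, so $\tau_*<\infty$ for nonzero data. Since $f$ is Lipschitz, $\|\p u\|_{H^1}$ is bounded on bounded time intervals. So is $\|\p u\|_{H^2}$, by the inequality $\|\p^2u\|_{L^4}^2\lesssim\|\p u\|_{H^1}\|\p u\|_{H^2}$. Hence $T_\eps=\infty$. In general, therefore, the quadratic terms can only determine when the solution leaves a neighborhood of zero.
\end{remark}

\subsection{Related works}

\noindent\textit{Lower bounds and global existence.}
The lower bounds of \cite{J87,H87} use Klainerman's vector fields \cite{K85}. Lindblad \cite{L90} extended the lifespan estimates to nonlinearities depending on $u$, and Godin \cite{G93} studied semilinear equations in the plane. For $n=3$, $h=0$, and $b\equiv0$, small solutions are global \cite{A03,L08,DLY}.

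\medskip
\noindent\textit{Shock formation.}
Alinhac \cite{A99a,A99b} proved that the lower bound is sharp for $g=g(\p u)$ and $h=0$, under a nondegeneracy condition on the radiation field. Ding, Witt, and Yin treated $g=g(u,\p u)$ and $h=0$, under a similar condition or in radial symmetry \cite{DWY2,DWY3,DWY4}. Christodoulou's geometric method \cite{C07}, developed for wave equations by Speck \cite{S16}, does not need such a condition. Klainerman, Wang, Yang, and Yu \cite{KWYY} recently obtained $\eps\log T_\eps\to\tau_*$ for all compactly supported data for the three-dimensional irrotational Euler equations.

\medskip
\noindent\textit{Blow-up of ODE type.}
John \cite{J81} showed that every nontrivial compactly supported solution of $\Box u=u_t^2$ in three dimensions blows up. As discussed in \cite{S20,Yu}, the mechanism is less well understood than for shocks. The sharp lifespan is known for radial solutions of a class of planar equations that includes the variational wave equation \cite{LWY}. It is also known for $u_{tt}=\sum_i\p_i(C_i(u)^2\p_iu)$ in the plane under a nondegeneracy condition \cite{DWY1}. Speck \cite{S20} constructed stable ODE-type blow-up for certain quasilinear equations. For the one-dimensional version of model (i), see \cite{GHZ,Su}.

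\medskip
\noindent\textit{The present work.}
We allow arbitrary $a,b,c$ and arbitrary data. This includes the range $ac>0$, in which the characteristics spread and the amplitude of the profile can blow up, and the range $bc\ne0$, in which the two mechanisms compete. Unlike several of the works above, we do not describe the solution near its first singularity. Fully nonlinear equations and semilinear terms of the form $u\,\p u$ are not treated.

\subsection{Main ideas of the proof}

Since $u\approx\lambda U$ and $\lambda\to0$, convergence to the profile does not by itself give breakdown. The rescaled solution must be followed until it is singular or of size $\lambda^{-1}$.

The first singularity of \eqref{eq:asym} may be very degenerate, and we avoid it. Suppose that the solution survives beyond $\tau_*$. Sard's theorem then provides a slightly later singular point of the profile that has no other singularity in its past and at which the blow-up time has nonzero derivative. Near this point $U_{qq}\ne0$, so we may use $p=U_q$ as a coordinate in place of $q$. This is the classical partial Legendre transform, used for free boundaries in \cite{KN}. It plays the role of Alinhac's unfolding, but requires no eikonal function. It turns \eqref{eq:asym} into a linear equation, and \eqref{eq:main} into a scalar hyperbolic equation in which $p$ is a time variable. The squared angular speed of propagation is proportional to $J=-p^2/U_{qq}$.

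At a shock, $J$ decreases through zero at a finite value of $p$. Its decrease yields a coercive spacetime integral, as in \cite{C07,S17}, which absorbs all error terms.

In the other case the singularity lies at $p=\infty$. There $J$ behaves like a power of $p$, which may be any real number, and the equation is dominated by an ODE. We prove a high-order energy estimate that loses a power of $p$ independent of the order, and recover the pointwise bounds by interpolation. This scheme comes from the study of Big Bang singularities \cite{FRS}; see \cite{KL,KaLi} for spacelike blow-up surfaces of semilinear equations. The assumed bound on $\p_r^2u$ is what allows the degenerate energy to control the first-order terms.

\medskip
\emph{Plan of the paper.}
Section~\ref{sec:profile} selects the singular point and reduces the theorems to three propositions. Section~\ref{sec:conv} proves convergence to the profile. Section~\ref{sec:legendre} introduces the transform. Sections~\ref{sec:fold} and~\ref{sec:riccati} treat the two types of singular point. Appendix~\ref{app:comp} contains a composition estimate.

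\section{Singular points of the asymptotic equation}\label{sec:profile}

We use the following facts from \cite[Section 6.2]{H97}. The radiation field is smooth, vanishes for $q\ge R_0$, and satisfies $|\p_q^j\p_\omega^\alpha U_0|\le C_{j,\alpha}\langle q\rangle^{-\nu-j}$. Put $W_0:=\p_qU_0$. If $u_L$ is the free wave with data $(u_0,u_1)$, then $\p_r(r^\nu u_L)\to W_0$ as $t\to\infty$, uniformly for bounded $q$. For $\xi>0$, the Fourier transform of $W_0(\cdot,\omega)$ is a nonzero constant times $\xi^\nu(\xi\widehat u_0+i\widehat u_1)(\xi\omega)$.

\subsection{Solution by characteristics}

Let $q(s,y,\omega)$ be the characteristic $q_s=aU+bU_q$ starting from $y$. Let $W$ be the value of $U_q$ on it, and put $\cJ=q_y$. Then $W_s=cW^2$ and $\cJ_s=aW\cJ+bW_y$. Hence, with $W_0'=\p_yW_0$,
\begin{equation}\label{eq:char}
\begin{gathered}
W=\frac{W_0}{1-cW_0s},\qquad \cJ=\cJ_0\,(1+bW_0'I),\\
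\cJ_0:=\exp\Bigl(a\int_0^sW\,ds'\Bigr),\qquad I:=\int_0^s\frac{ds'}{\cJ_0\,(1-cW_0s')^2},\\
q=y-\int_y^\infty(\cJ-1)\,dy',\qquad U=-\int_y^\infty W\cJ\,dy'.
\end{gathered}
\end{equation}
Where $c\ne0$ we write $k:=a/c$, so that $\cJ_0=(1-cW_0s)^{-k}$. Define
\begin{equation}\label{eq:tau}
\tau_R:=\frac1{(cW_0)_+},\qquad \tau(y,\omega):=\sup\{s<\tau_R:1+bW_0'I(s)>0\},\qquad\tau_*=\min\tau.
\end{equation}
As $s\uparrow\tau<\infty$, either $W$ or $W_y/\cJ$ is unbounded, so this is the lifespan of \eqref{eq:asym}.

The function $\tau$ is lower semicontinuous and at most $\tau_R$. It is smooth on the set $\{\tau<\tau_R\}$, which is open by the implicit function theorem. It is therefore continuous with values in $(0,\infty]$. It tends to infinity as $|y|\to\infty$.

Formulas \eqref{eq:char} define a smooth solution of \eqref{eq:asym} on
\[
\cD:=\Bigl\{(s,y,\omega):0\le s<\min_{y'\ge y}\tau(y',\omega)\Bigr\},
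\]
which we identify with its image in the variables $(s,q,\omega)$. For $s\le\theta<\tau_*$, the functions $W$ and $\cJ-1$ are symbols of order $-3/2$ in $y$, and $\cJ$ is bounded below. Consequently,
\begin{equation}\label{eq:symbol}
|\p_s^i\p_q^j\p_\omega^\alpha U|\le C_{i,j,\alpha,\theta}\langle q\rangle^{-j},\qquad 0\le s\le\theta.
\end{equation}

The substitution $u\mapsto-u$ changes the signs of $a,b,c,U$ and preserves $\tau$. We use it freely.

\subsection{Fold points and Riccati points}

We call $(y_0,\omega_0)$ \emph{exposed} if $s_0:=\tau(y_0,\omega_0)$ is finite, $\tau$ is smooth nearby with $\tau_y>0$, and $\tau(y,\omega_0)>s_0$ for all $y>y_0$. Near such a point, $\cD=\{s<\tau(y,\omega)\}$.

An exposed point is a \emph{fold point} if $\tau<\tau_R$ there. It is a \emph{Riccati point} if $\tau=\tau_R$ nearby and, with the sign of $u$ chosen so that $c(\omega_0)>0$, one of the following holds:
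\begin{enumerate}[(R1)]
\item $b\equiv0$;
\item $b(\omega_0)<0$;
\item $b(\omega_0)>0$ and $b|W_0'|<(a-c)W_0$ at the point.
\end{enumerate}
At a Riccati point we have $W_0>0$ and $W_0'<0$. In case (R3) we also have $k(\omega_0)>1$.

\begin{lemma}\label{lem:select}
Let $\tau_*<\theta<\infty$. There is a fold point or a Riccati point with $s_0<\theta$. If $b\not\equiv0$ and $ac\le0$, there is a fold point with $s_0<\theta$.
\end{lemma}

\begin{proof}
Choose $\omega_0$ with $s_*:=\min_y\tau(y,\omega_0)<\theta$, and with $b(\omega_0)\ne0$ unless $b\equiv0$. This is possible because $\tau$ is continuous and $b$ is a polynomial. We suppress $\omega_0$ from the notation.

Let $y_*$ be the largest minimizer of $\tau$. For $s_0>s_*$, let $y_0$ be the largest $y$ with $\tau(y)\le s_0$. Then $\tau(y_0)=s_0$, and $y_0\to y_*$ as $s_0\downarrow s_*$. By Sard's theorem, we may take $s_0$ arbitrarily close to $s_*$ and a regular value both of $\tau_R$ and of the restriction of $\tau$ to $\{\tau<\tau_R\}$. If $\tau(y_0)<\tau_R(y_0)$, we have a fold point. This happens for $s_0$ near $s_*$ whenever $\tau(y_*)<\tau_R(y_*)$.

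It remains to consider the case where $\tau=\tau_R$ at both $y_*$ and $y_0$. Normalize $c>0$. Since $y_*$ minimizes $\tau_R$, we have $W_0'(y_*)=0$. Since $s_0$ is a regular value, $W_0'(y_0)<0$. If $b>0$, then $\tau(y_0)=\tau_R(y_0)$ forces $I$ to stay bounded as $s\uparrow\tau_R$. This means that $k>1$, and the limit of $I$ is then $1/((a-c)W_0)$. Thus (R3) holds for $y_0$ near $y_*$. In each of the three cases, $1+bW_0'I$ stays positive up to time $\tau_R$ for all nearby $(y,\omega)$. We therefore have a Riccati point.

Finally, let $b(\omega_0)\ne0$ and $ac\le0$, and suppose that $\tau(y_*)=\tau_R(y_*)$. Where $cW_0>0$ we have $I\ge s/(1-cW_0s)$. Since $1+bW_0'I>0$ for $s<s_*$, the function $d:=1-cW_0s_*\ge0$ satisfies $(b/c)d'\le d$ there. As $d(y_*)=0$, Gronwall's inequality gives $d=0$ on a half-line. This contradicts the decay of $W_0$.
\end{proof}

\subsection{Proof of the main results}

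We write $U^\eps:=\eps^{-1}r^\nu u$, as a function of $(s,q,\omega)$. A \emph{solution up to slow time $\theta$} is a smooth solution of \eqref{eq:main} on $[0,t_\eps(\theta)]\times\R^n$. The next three propositions are proved in Sections~\ref{sec:conv}, \ref{sec:fold}, and~\ref{sec:riccati}.

\begin{proposition}\label{prop:conv}
\begin{enumerate}[(i)]
\item Let $\theta<\tau_*$. For small $\eps$ there is a solution up to slow time $\theta$, and its $C^2$ norm tends to zero with $\eps$.
\item Let $\theta>0$, and suppose that solutions up to slow time $\theta$ exist along a sequence $\eps\to0$. Then $U^\eps\to U$ in $C^\infty$ on compact subsets of $\cD\cap\{0<s<\theta\}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:fold}
Suppose that there is a fold point with $s_0<\theta\le\tau_*+1$. Then, for small $\eps$, there is no solution up to slow time $\theta$.
\end{proposition}

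\begin{proposition}\label{prop:riccati}
There is $\delta_0>0$, depending only on $g,h,u_0,u_1$, with the following property. Suppose that there is a Riccati point with $s_0<\theta\le\tau_*+1$. Then, for small $\eps$, there is no solution up to slow time $\theta$ for which either of the following holds:
\begin{enumerate}[(A)]
\item $\sum_{|\alpha|\le2}|\p^\alpha u|<\delta_0$;
\item $g,h$ depend on $u$ alone, $a\ne0$ wherever $c\ne0$, and either $|u|<\delta_0$ or $k(\omega_0)<0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:blowup}]
All the lower bounds follow from Proposition~\ref{prop:conv}(i). For the upper bounds, let $\tau_*<\theta\le\tau_*+1<\infty$. Apply Proposition~\ref{prop:fold} or~\ref{prop:riccati} at the point given by Lemma~\ref{lem:select}, and let $\theta\downarrow\tau_*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weaknull}]
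If $b\equiv c\equiv0$, then $\tau\equiv\infty$. For the converse, suppose that $W_0(\cdot,\omega)\equiv0$ on an open set of directions. By analyticity, $|\xi|\widehat u_0+i\widehat u_1\equiv0$. Since the data are real, they vanish. Hence $W_0(\cdot,\omega)\not\equiv0$ on a dense set of directions. In these directions $W_0$ takes both signs, because $U_0\to0$ as $|q|\to\infty$.

If $c\not\equiv0$, it follows that $\tau_R$ is somewhere finite. If $c\equiv0$ and $b\not\equiv0$, choose such a direction with $b\ne0$, and a component of $\{W_0\ne0\}$ on which $aW_0\le0$. It contains a point with $bW_0'<0$. There $I\ge s$, so $\tau<\infty$. The last assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Convergence to the asymptotic profile}\label{sec:conv}

\subsection{The equation near the light cone}

Let $z$ be normal coordinates on the sphere. We write $X=(s,z)\in\R^n$ and $\nabla=\nabla_X$, and use $i,j$ for the components of $X$. Define the covectors $E^j:=\lambda^{-1}dX^j$. Then $E^s=dt$, and the $E^z$ are spatial, orthogonal to $\omega$, and of size $(\lambda r)^{-1}$. Put $\chi:=(t/r)^\nu$, and write $U$ for $U^\eps$ in the next three formulas. We have
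\begin{equation}\label{eq:du}
u=\lambda\chi U,\qquad \p u=\lambda\chi\bigl(U_q\ho+\lambda U_jE^j-\nu r^{-1}U\,dr\bigr).
\end{equation}
Dividing \eqref{eq:main} by $\lambda^2\chi$, we obtain
\begin{equation}\label{eq:exact}
\lambda^{-1}g(\ho,\ho)U_{qq}+2g(\ho,E^j)U_{qj}+\lambda g(E^i,E^j)U_{ij}=\mathcal F,
\end{equation}
where
\begin{equation}\label{eq:calF}
\mathcal F=\frac{h(\p u,\p u)}{\lambda^2\chi}+\frac{B_0(g-g_0)}{\lambda t}U_q+\frac{B_1(g)\cdot(U,\lambda tU_s,U_z)}{\lambda t^2}.
\end{equation}
Here $B_0,B_1$ are linear maps depending smoothly on $(z,q/t)$. The coefficient of $U_q$ vanishes for $g=g_0$ because $\Delta r=2\nu/r$.

\subsection{Energy and comparison estimates}

We call $\mathcal K=\{s_1\le s\le s_2,\ q\ge\uq(s,\omega)\}$ a \emph{front region} if $\mathcal K\subset\cD$, the function $\uq$ is smooth, and $\uq_s>aU+bU_q$ on $q=\uq$.

Let $Z$ range over the translations, the Lorentz fields, and the scaling field, and let $N\ge12$ be even. On time slices $\Sigma_t$ equal to $\R^n$ or to $\{q\ge\uq\}$, put
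\[
\cE_N(t):=\sum_{|I|\le N}\|\p Z^Iu\|_{L^2(\Sigma_t)},\qquad \mathcal M(t):=\sum_{|I|\le N/2+2}\|\p Z^Iu\|_{L^\infty(\Sigma_t)}.
\]

\begin{lemma}\label{lem:Zenergy}
Suppose that $\sum_{|I|\le N/2+3}|Z^Iu|$ is sufficiently small on $\Sigma_t$ for $t_1\le t\le T$, and that the lateral boundary, if present, is spacelike for $g$. Then
\[
\cE_N(T)\le C_N\cE_N(t_1)\exp\Bigl(C_N\int_{t_1}^T\mathcal M\,dt\Bigr).
\]
\end{lemma}

\begin{proof}
For $|I|\le N$, the function $g^{\alpha\beta}\p_\alpha\p_\beta Z^Iu$ is a sum of bounded multiples of
\[
\p Z^{I_1}u\,\p Z^{I_2}u,\qquad Z^{I_1}u\,\p^2Z^{I_2}u\quad(|I_2|<N),\qquad Z^{I_1}u\,\p Z^{I_2}u\,\p Z^{I_3}u.
\]
All the multi-indices have length at most $N$, and at most one in each term has length greater than $N/2+1$. For $f$ vanishing on $q\ge R_0$ we have, as in \cite{L90},
\[
\langle q\rangle|\p f|\lesssim\sum|Zf|,\qquad \|\langle q\rangle^{-1}f\|_{L^l(\Sigma_t)}\lesssim\|\p_rf\|_{L^l(\Sigma_t)}\quad(l=2,\infty).
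\]
The second inequality is proved by integrating inward along rays, so it holds on both kinds of slice. Each of the terms above is therefore $O(\mathcal M\cE_N)$ in $L^2$. Moreover $|\p g|\lesssim\mathcal M$, and the lateral energy flux has the favorable sign. The energy inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $\mathcal K$ be a front region, $\Sigma_t=\{q\ge\uq\}$, $t_1=\max\{\eps^{-1},t_\eps(s_1)\}$, and $2t_1\le T\le t_\eps(s_2)$. Suppose that $\cE_N\le B\eps$ on $[t_1,T]$ for a fixed $B$, and that $U^\eps_q-U_q\to0$ uniformly on $\Sigma_{t_1}$. Then $U^\eps-U\to0$ in $C^{N-3}$ with respect to $(\log t,q,\omega)$, uniformly in $T$. Moreover,
\[
\mathcal M\le(C_*+o(1))\lambda,
\]
where $C_*$ depends only on $N$, $s_2$, and the constants in \eqref{eq:symbol} restricted to $\mathcal K$.
\end{lemma}

\begin{proof}
We have $t(\p_t+\p_r)=t\p_t+r\p_r-q\p_r$, and $q$ is bounded on the support. Sobolev's inequality in $(q,\omega)$ thus bounds $U^\eps$ and $U^\eps_q$ in $C^{N-2}$ with respect to $(\log t,q,\omega)$. Since $\p_{\log t}=\lambda t\p_s$, equations \eqref{eq:du}--\eqref{eq:calF} give
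\begin{equation}\label{eq:approx}
U^\eps_{sq}+(aU^\eps+bU^\eps_q)U^\eps_{qq}-c(U^\eps_q)^2=O\bigl(\lambda+(\lambda t^2)^{-1}\bigr).
\end{equation}
The integral of the right-hand side in $s$ is $O(\lambda(t_1)+t_1^{-1})=o(1)$.

Subtract \eqref{eq:asym} and integrate along the characteristics of $U$, which stay in $\mathcal K$ when followed backward. On each slice, $|U^\eps-U|\lesssim\sup|U_q^\eps-U_q|$. Gronwall's inequality gives uniform convergence, and interpolation gives convergence in $C^{N-3}$.

Finally, $\lambda^{-1}\p Z^Iu$ is a combination of derivatives of $U^\eps$ with respect to $\p_{\log t}$, $\p_\omega$, $\p_q$, and $q\p_q$. The coefficients are bounded independently of $\mathcal K$ once $|q|\le t/2$. This gives the bound for $\mathcal M$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:conv}}

\emph{(i)} We use the Klainerman--Sobolev inequality
\[
|\p Z^Iu|\lesssim\langle t\rangle^{-\nu}\langle q\rangle^{-1/2}\cE_N,\qquad|I|\le N-2,
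\]
with $\Sigma_t=\R^n$. It also gives $|Z^Iu|\lesssim\cE_N$, by integration along rays.

Lemma~\ref{lem:Zenergy} and a continuity argument give $\cE_N\lesssim\eps$ for $t\le2/\eps$. On this interval, the proof of that lemma shows that $\|\Box Z^Iu\|_{L^2}\lesssim\eps^2\langle t\rangle^{-\nu}$ for $|I|<N$. Hence $\|\p Z^I(u-\eps u_L)\|_{L^2}\lesssim\eps^{3/2}$. It follows that $U_q^\eps\to W_0$ at $t=1/\eps$, uniformly for bounded $q$.

Now assume that $\cE_N\le B\eps$ on $[0,T]$, where $2/\eps\le T\le t_\eps(\theta)$. Take $\uq=-L+Cs$ with $C>\sup|aU+bU_q|$ and $L$ large. Use Lemma~\ref{lem:compare} for $q\ge\uq$ and the Klainerman--Sobolev inequality for $q\le\uq$. For $t\ge1/\eps$ this gives
\[
\mathcal M\le\bigl(C_*+o(1)+CBL^{-1/2}\bigr)\lambda
\]
on all of $\R^n$. By \eqref{eq:symbol}, $C_*$ is independent of $L$ and $B$. If $L$ is large in terms of $B$ and $\eps$ is small, Lemma~\ref{lem:Zenergy} yields $\cE_N\le C\eps\exp(C_N(C_*+1)\theta)$. This improves the assumption when $B$ is large. The solution therefore continues to $t_\eps(\theta)$, with $C^2$ norm $O(\eps)$.

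\medskip
\emph{(ii)} Let $(s',y',\omega')\in\cD$ with $0<s'<\theta$. Choose a smooth function $Y(\omega)$ that equals its minimum, slightly less than $y'$, near $\omega'$, and that exceeds $R_0$ outside a small neighborhood of $\omega'$. For small $d>0$, the set
\[
\{s_1\le s\le s'+d,\ y\ge Y(\omega)+ds\},\qquad s_1:=\tfrac12\min\{s',\tau_*\},
\]
lies in $\cD\cap\{s<\theta\}$ and contains the given point in its interior. It is a front region, since $\uq_s=aU+bU_q+d\cJ$.

By uniqueness and the proof of (i), the hypotheses of Lemma~\ref{lem:compare} hold up to slow time $3s_1/2$. As long as $\cE_N\le B\eps$ on the slices $\{q\ge\uq\}$, that lemma shows that the conormal $\xi=d(q-\uq)$ satisfies
\[
g(\xi,\xi)=2\lambda\bigl(aU+bU_q-\uq_s+o(1)\bigr)<0.
\]
Lemma~\ref{lem:Zenergy} then improves the energy bound, for $B$ large. Thus Lemma~\ref{lem:compare} applies on the whole region, for every $N$.

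For $n=2$ this proves the claim, since $\lambda t=s/2$. For $n=3$, every fixed derivative in $(s,q,\omega)$ of the right-hand side of \eqref{eq:approx} is $O(\eps^{-K}e^{-s_1/\eps})$ for some $K$. Convergence of the $s$-derivatives follows by differentiating \eqref{eq:approx} repeatedly. \qed

\section{The partial Legendre transform}\label{sec:legendre}

From now on $\tau_*/2\le s\le\tau_*+1$. We write $U$ for $U^\eps$, and mark objects belonging to the asymptotic solution with a superscript $0$. Put
\[
\ell:=\begin{cases}1,&n=2,\\ \eps,&n=3,\end{cases}\qquad\qquad\kappa:=\lambda\ell^{-2}.
\]
The ratio $\lambda t/\ell$ equals $s/2$ or $1$. The function $\lambda$ is decreasing in $s$, and
\begin{equation}\label{eq:lambda}
|\p_s^j\lambda|\le C_j\ell^{-j}\lambda,\qquad \sup_s\ell^{-K}\lambda^{d}\to0\quad\text{as }\eps\to0,\ \text{ for all }K,d>0.
\end{equation}

\subsection{The transformed equation}

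Let $L(X)$ be an affine function, and put $V:=U+qL$. Where $V_q>0$ and $V_{qq}<0$, we use $\sigma$ and $X$ as coordinates, and set
\[
p:=V_q=e^\sigma,\qquad \psi:=V/p-q,\qquad J:=-p^2/V_{qq}>0.
\]
Then
\begin{equation}\label{eq:relations}
V=-p\psi_\sigma,\qquad q=-\psi-\psi_\sigma,\qquad J=-V_\sigma=-pq_\sigma=p(\psi_{\sigma\sigma}+\psi_\sigma).
\end{equation}
The derivatives of $V$ at fixed $q$ are
\[
V_j=p\psi_j,\qquad V_{qj}=-q_jV_{qq},\qquad V_{ij}=p\psi_{ij}+q_iq_jV_{qq}.
\]
In what follows, $\nabla$ is taken at fixed $\sigma$. Equation \eqref{eq:exact} becomes
\begin{equation}\label{eq:legendre}
\Lambda J=-\lambda^{-1}g(\Xi,\Xi),
\end{equation}
where
\[
\Xi:=\ho-\lambda q_jE^j,\qquad \Lambda:=\frac{\mathcal F+2g(\ho,E^j)L_j}{p^2}-\frac\lambda p\,g(E^i,E^j)\psi_{ij}.
\]
The same computation turns \eqref{eq:asym} into the linear equation
\begin{equation}\label{eq:linear}
p^{-2}\bigl(c(p-L)^2+L_s\bigr)J^0=q^0_s-aU^0-b(p-L).
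\end{equation}

We will construct $\psi$ on a shrinking family of closed cubes $Q_\sigma\subset\{s<\theta\}$, using the following \emph{continuation principle}. Suppose that $u$ is a solution up to slow time $\theta$, and that $\psi$ is defined for $\sigma_1\le\sigma<\sigma^*<\infty$, with $J$ bounded and $|q|\le t/2$. Then $\psi$ extends beyond $\sigma^*$, with $J>0$. Indeed, $q$ has a limit by \eqref{eq:relations}, and $V_{qq}$ is negative at the limit points. The implicit function theorem then applies to $V_q=p$.

\subsection{The linearized operator}

Where $\Lambda\ne0$, equation \eqref{eq:legendre} has the form
\begin{equation}\label{eq:F}
\psi_{\sigma\sigma}=F(\sigma,X,Y),\qquad Y:=(\psi,\psi_\sigma,\nabla\psi,\nabla\psi_\sigma,\nabla^2\psi).
\end{equation}
The variable $\nabla\psi_\sigma$ enters only through $\Xi$, and $\nabla^2\psi$ only through $\Lambda$. The principal part of the linearization is therefore
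\begin{equation}\label{eq:P}
P=\p_\sigma^2+2\beta\cdot\nabla\p_\sigma-G^{ij}\p_i\p_j,\qquad \beta^j=\frac{g(\Xi,E^j)}{p\Lambda},\qquad G^{ij}=\frac{\mu^2g(E^i,E^j)}{\Lambda},
\end{equation}
where $\mu:=\sqrt{\lambda J}/p$.

For $\xi\in\R^n$, put $|\xi|_E:=|\xi_s|+\ell^{-1}|\xi_z|$. Suppose that $\Lambda$ is bounded above and below by positive constants, that $|q|\le t/2$, and that $|g-g_0|+|\Xi-\ho|+\lambda J\lesssim m$ with $m$ small. Since $g_0(\ho,E^s)=1$ and $g_0(\ho,E^z)=0$, we have
\begin{equation}\label{eq:frame}
\begin{gathered}
\beta^s\approx p^{-1},\qquad|\beta^z|\lesssim\frac m{\ell p},\qquad|\xi_s|\lesssim p|\beta\cdot\xi|+m|\xi|_E,\\
g(E^i,E^j)\xi_i\xi_j\ge C^{-1}|\xi|_E^2-Cp^2(\beta\cdot\xi)^2.
\end{gathered}
\end{equation}
Let $D:=\p_\sigma+\beta\cdot\nabla$ and $H:=\beta\otimes\beta+G$. Because $p^2\mu^2=\lambda J$ is small, \eqref{eq:frame} gives
\begin{equation}\label{eq:e}
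e[\phi]:=(D\phi)^2+H^{ij}\phi_i\phi_j+\phi^2\approx\phi_\sigma^2+(\beta\cdot\nabla\phi)^2+\mu^2|\nabla\phi|_E^2+\phi^2.
\end{equation}

\begin{lemma}\label{lem:identity}
Under these assumptions, suppose that the faces of $Q_\sigma$ move inward with speed at least $|\beta|+|H|^{1/2}$. Then
\[
\frac d{d\sigma}\int_{Q_\sigma}e[\phi]\le\int_{Q_\sigma}\bigl(2D\phi\,(P\phi+\phi)+\mathcal N[\phi]\bigr),
\]
where, with $B:=\beta\cdot\nabla\phi$,
\[
\begin{split}
\mathcal N[\phi]={}&(\operatorname{div}\beta)(e[\phi]-2BD\phi)+2(D\phi+B)\,\beta_\sigma\cdot\nabla\phi+(DG^{ij})\phi_i\phi_j\\
&-2(\p_jG^{ij})\phi_iD\phi-2G^{ij}\phi_i\,(\p_j\beta)\cdot\nabla\phi.
\end{split}
\]
\end{lemma}

\begin{proof}
We have $P=D^2-H^{ij}\p_i\p_j-(D\beta)\cdot\nabla$ and $D\phi_j=\p_jD\phi-(\p_j\beta)\cdot\nabla\phi$. These identities give
\[
\p_\sigma e+\p_j\bigl(\beta^je-2H^{ij}\phi_iD\phi\bigr)=2D\phi\,(P\phi+\phi)+\mathcal N[\phi].
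\]
The flux is bounded by $(|\beta|+|H|^{1/2})e$, and the claim follows by integration.
\end{proof}

\section{Breakdown at a fold point}\label{sec:fold}

We prove Proposition~\ref{prop:fold}. Suppose that solutions up to slow time $\theta$ exist along a sequence $\eps\to0$. Let $X_0=(s_0,0)$ correspond to the fold point.

\subsection{Choice of coordinates}

At the fold point, $bW_y=\cJ_s<0$. We choose the sign of $u$ so that $W_y<0$. Since $s_0<\tau_R(y,\omega_0)$ for all $y\ge y_0$, the functions in \eqref{eq:char} are smooth in a full neighborhood of $(s_0,y_0,\omega_0)$.

Choose $L$ so that, at this point, $p=W+L$ satisfies
\[
p=1,\qquad dp=c_1\,d(s-\tau),\qquad c_1:=-W_y/\tau_y>0.
\]
Then $cW^2+L_s=c_1$ at the point. The variables $(\sigma,X)$ are local coordinates in $(s,y,z)$-space. In them, $\psi^0$ is a smooth solution of \eqref{eq:linear} in a full neighborhood of $(0,X_0)$. The function $J^0=-p^2\cJ/W_y$ is a smooth positive multiple of
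\[
\tau-s=-\sigma/c_1+O(\sigma^2+|X-X_0|^2).
\]

Let $K_0=1+4/c_1$. For $|\sigma|\le\rho$, let $Q_\sigma$ be the cube with center $X_0$ and half-side $K_0(2\rho-\sigma)$. Put $\beta^0:=\bigl(p/(2cW^2+2L_s),0\bigr)$. For small $\rho$, the following hold:
\begin{enumerate}[(i)]
\item the face $\{-\rho\}\times Q_{-\rho}$ is a compact subset of $\cD\cap\{0<s<\theta\}$;
\item $J^0(\rho,X_0)<0$;
\item $|\beta^0|\le1/c_1$ and $(\p_\sigma+\beta^0\cdot\nabla)J^0\le-2c_2<0$ throughout the region.
\end{enumerate}
By Proposition~\ref{prop:conv}(ii), $\psi$ is defined near the face $\sigma=-\rho$, and $\widetilde\psi:=\psi-\psi^0\to0$ in $C^\infty$ there.

\subsection{The energy estimate}

Let $N=10$ and $\phi_\alpha=\nabla^\alpha\widetilde\psi$. Put
\[
\cE:=\sum_{|\alpha|\le N}\int_{Q_\sigma}e[\phi_\alpha],\qquad \mathcal S:=\sum_{|\alpha|\le N}\int_{Q_\sigma}\lambda|\nabla\phi_\alpha|_E^2.
\]
We make the bootstrap assumption that $\|(\widetilde\psi,\widetilde\psi_\sigma)\|_{H^N(Q_\sigma)}$ is at most a small constant. This bounds eight derivatives of $(\psi,\psi_\sigma)$ pointwise.

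Call a quantity \emph{negligible} if it is pointwise $O(\lambda\ell^{-K})$ for some $K$. By \eqref{eq:lambda}, a negligible multiple of $|\nabla\phi|$ is $o(1)\sqrt\lambda|\nabla\phi|_E$.

By \eqref{eq:du}, \eqref{eq:calF}, and \eqref{eq:legendre}, we have $F=F^0+F^1$. Here $F^0$ is the affine function of $Y$ given by \eqref{eq:linear}, and each fixed derivative of $F^1$ is negligible for bounded $Y$. In particular, $\beta-\beta^0$, $G$, and their first derivatives are negligible, and \eqref{eq:frame} holds with negligible $m$. The speed condition of Lemma~\ref{lem:identity} holds by (iii). Also $J-J^0$ is small in $C^1$, by \eqref{eq:relations} and \eqref{eq:F}. Hence $DJ\le-c_2$.

Apply $\nabla^\alpha$ to the equation for $\widetilde\psi$. Outside $P\phi_\alpha$, the affine part contributes bounded multiples of $\phi_{\alpha'}$, $\p_\sigma\phi_{\alpha'}$, and $\p_s\phi_{\alpha'}$, with $|\alpha'|\le N$. Each remaining term has a negligible coefficient and at most one factor that is not bounded pointwise. That factor is one of $\phi_{\alpha'}$, $\p_\sigma\phi_{\alpha'}$, $\nabla\phi_{\alpha'}$. Using \eqref{eq:frame} for $\p_s\phi_{\alpha'}$, we obtain
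\[
\|P\phi_\alpha\|_{L^2}\le C\cE^{1/2}+o(1)(1+\mathcal S^{1/2}).
\]

In the same way, all terms of $\mathcal N[\phi]$ other than $(DG^{ij})\phi_i\phi_j$ are at most $Ce[\phi]+o(1)\lambda|\nabla\phi|_E^2$. Since $J>0$, $\beta^s>0$, and $\lambda$ is decreasing,
\[
-C\lambda/\ell\le D(\lambda J)\le-c_2\lambda.
\]
By \eqref{eq:frame}, it follows that
\[
(DG^{ij})\phi_i\phi_j=\frac{D(\lambda J)}{p^2\Lambda}g(E^i,E^j)\phi_i\phi_j+O(\mu^2|\nabla\phi|_E^2)\le-c_3\lambda|\nabla\phi|_E^2+Ce[\phi]
\]
for some $c_3>0$. Lemma~\ref{lem:identity} now gives
\[
\cE'+c_3\mathcal S\le C\cE+o(1)(1+\mathcal S).
\]

Thus $\cE=o(1)$, which improves the bootstrap assumption. By the continuation principle, $\psi$ extends to $\sigma=\rho$ with $J>0$. On the other hand, $J(\rho,X_0)\to J^0(\rho,X_0)<0$. This contradiction proves Proposition~\ref{prop:fold}. \qed

\section{Breakdown at a Riccati point}\label{sec:riccati}

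We prove Proposition~\ref{prop:riccati}. Suppose that solutions satisfying (A) or (B) exist along a sequence $\eps\to0$. We take $L=0$, so that $V=U$, and write $\delta$ for $\delta_0$.

\subsection{Parameters and bootstrap assumptions}

Put $k_0:=k(\omega_0)$ and
\[
\gamma:=\begin{cases}k_0&\text{in cases (R1), (R3)},\\ \max\{k_0,1\}&\text{in case (R2)},\end{cases}\qquad\bar\gamma:=\max\{\gamma,1\}.
\]
Since $cW_0s_0=1$ at the point, $|c(\omega_0)|$ has a positive lower bound depending only on the equation and the data. Hence $|k_0|$ has such an upper bound. In case (B), compactness also gives such a lower bound $k_{\min}\in(0,1]$ for $|k_0|$. We set $\eta=1/100$ in case (A) and $\eta=k_{\min}/100$ in case (B).

The parameters are chosen in the order
\[
\eta\ \longrightarrow\ N\ \longrightarrow\ \delta\ \longrightarrow\ \rho\ \longrightarrow\ p_1\ \longrightarrow\ \eps.
\]
Constants written $C$, or implied by $\lesssim$, depend only on the equation and the data. Constants $C_N$ may also depend on $N$. Constants $C'$ may depend on the point and on $N,\delta,\rho$, but not on $p_1$ or $\eps$. The symbol $o(1)$ refers to $\eps\to0$ and is uniform in $(\sigma,X)$. The choices of $N$ and $\delta$ will involve only $C$ and $C_N$, so $\delta$ does not depend on the point.

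For $X$ near $X_0$ and $p$ large, the equation $W=p$ reads $W_0(y,\omega)=p/(1+cps)$. It determines a point of $\cD$, with $y$ a smooth function of $(1/p,X)$. From \eqref{eq:char} we compute
\begin{equation}\label{eq:J0}
J^0=\frac{W_0^2}{|W_0'|}\Bigl(\frac p{W_0}\Bigr)^{k}-\frac bc\,p\int_1^{p/W_0}x^{k-2}\,dx.
\end{equation}
In case (R3), the function $p^{-k}J^0$ has a positive limit as $p\to\infty$.

Let $Q_\sigma$ be the cube with center $X_0$ and half-side $\rho+p^{-1/4}$. We consider $\sigma\ge\sigma_1:=\log p_1$, where $p_1^{-1/4}\le\rho\le1$. Take $\rho$ so small that, on these cubes, $s<\theta$, $c\ge c(\omega_0)/2$, $|k-k_0|\le\eta/2$, and the strict inequalities in (R2) or (R3) persist. For $|\alpha|\le N+1$ and all large $p$, formula \eqref{eq:J0} and integration of \eqref{eq:relations} give
\begin{equation}\label{eq:initial}
J^0>p^{\gamma-\eta},\quad|\nabla^\alpha J^0|<p^{\gamma+\eta},\quad|\nabla^\alpha U^0|<p^{\gamma_++2\eta},\quad|\nabla^\alpha q^0|<p^{\bar\gamma-1+2\eta}.
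\end{equation}
By Proposition~\ref{prop:conv}(ii), $\psi$ is defined near $\sigma=\sigma_1$ and converges to $\psi^0$ in $C^\infty$ there. In particular, it satisfies \eqref{eq:initial} at $\sigma_1$.

On an interval $[\sigma_1,\sigma^*)$, we assume that $\psi$ is defined and that
\begin{equation}\label{eq:boot}
|q|\le t/2,\qquad J\ge p^{\gamma-3\eta},\qquad|\nabla^\alpha J|\le p^{\gamma+3\eta}\quad(|\alpha|\le6).
\end{equation}

\subsection{Preliminary estimates}

The nonlinear terms will be functions of
\[
w:=\begin{cases}\lambda(U,p)&\text{in case (A)},\\ \lambda U&\text{in case (B)},\end{cases}\qquad\qquad v:=\kappa(1,Y).
\]
To measure them, put
\[
\begin{gathered}
m:=\min\{\delta,\kappa p^{\bar\gamma+5\eta}\},\qquad M:=1+\frac\lambda m\|U\|_{C^4(Q_\sigma)},\\
\zeta:=\kappa\bigl(1+\|(\psi,\psi_\sigma,\psi_{\sigma\sigma})\|_{C^6(Q_\sigma)}\bigr).
\end{gathered}
\]

\begin{lemma}\label{lem:sizes}
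For each fixed $K$ and small $\eps$,
\begin{equation}\label{eq:sizes}
|w|+\zeta\lesssim m,\qquad\ell^{-K}m^{1/2}\le p^\eta,\qquad M\le C'p^{7\eta},\qquad\zeta M^2=o(1).
\end{equation}
In case (A), we also have
\begin{equation}\label{eq:sizesA}
\lambda p^2\lesssim\delta J,\qquad\zeta+p\zeta/J\lesssim p^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Integrating \eqref{eq:relations}, we obtain, for $|\alpha|\le6$,
\begin{equation}\label{eq:low}
|\nabla^\alpha U|\lesssim p^{\gamma_++4\eta},\qquad|\nabla^\alpha(q,\psi,\psi_\sigma,\psi_{\sigma\sigma})|\lesssim p^{\bar\gamma-1+4\eta}.
\end{equation}
In case (B) with $\gamma<0$, the integrals converge and both right-hand sides may be replaced by $p_1^{4\eta}$. Then $u=o(1)$ at the points under consideration. Thus $\lambda|U|\lesssim\delta$ in all cases. In case (A), the identities $\p_r^j(r^\nu u)=\eps\p_q^jU$ for $j=1,2$ give $\lambda p\lesssim\delta$ and $\lambda p^2/J\lesssim\delta$. It follows that $|w|\lesssim m$.

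Next we note a consequence of \eqref{eq:lambda}: for small $\eps$,
\begin{equation}\label{eq:absorb}
0\le f\lesssim\min\{1,\kappa p^C\}\quad\Longrightarrow\quad\ell^{-K}f^{1/2}\le p^\eta.
\end{equation}
Indeed, $f\lesssim(\kappa p^C)^{d}$ for every $d\in(0,1)$. This proves the second bound in \eqref{eq:sizes}.

For $\sigma\ge\sigma_1+1$ we have $\lambda\int_{\sigma-1}^\sigma J=\lambda|U(\sigma)-U(\sigma-1)|\lesssim1$. Therefore
\[
\lambda\lesssim p^{-\gamma+3\eta}.
\]
For $\sigma\le\sigma_1+1$, the same bound holds because $\eps$ is small. Together with \eqref{eq:low}, it gives $M\le C'p^{7\eta}$.

We turn to $\zeta\lesssim\kappa p^{\bar\gamma-1+4\eta}$. In case (A), the bounds on $\lambda$ and \eqref{eq:lambda} give $\kappa\le o(1)p^{-\bar\gamma+4\eta}$, so $\zeta\le o(1)p^{-1+8\eta}$. In case (B) with $\gamma>0$, they give $\zeta\le o(1)p^{-\min\{\gamma,1\}+8\eta}$. In case (B) with $\gamma<0$, we have $\zeta=o(1)$ and $M\lesssim p_1^{4\eta}$. In each case $\zeta M^2=o(1)$ and $\zeta\lesssim m$.

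It remains to bound $p\zeta/J$ in case (A). If $\gamma\ge1$, it is $O(\kappa p^{7\eta})=O(p^{-1+11\eta})$. If $\gamma<1$, it is $O(\ell^{-2}p^{-1+4\eta}f)$ with $f=\lambda p^2/J$, and \eqref{eq:absorb} applies.
\end{proof}

We now describe the dependence of the equation on $(w,v)$. By \eqref{eq:du},
\begin{equation}\label{eq:Theta}
\p u=\lambda p\chi\,\Theta,\qquad\Theta:=\ho+\lambda\psi_jE^j+\nu r^{-1}\psi_\sigma\,dr.
\end{equation}
The first term of $\mathcal F/p^2$ is $\chi h(\Theta,\Theta)$. Since $1/t$ is $\ell\kappa$ times a smooth function of $s$, the quantities $q/t$, $\chi$, $\ell E^z$, $\Xi$, and $\Theta$ are smooth functions of $(X,\ell,v)$. In the second term of $\mathcal F/p^2$, the factor $(g-g_0)/(\ell p)$ is a combination of $\ell\kappa\psi_\sigma$ and $\ell\kappa$ with smooth coefficients. The remaining terms of $\Lambda$ are smooth multiples of $v/p$.

Thus $g$ and $\Lambda$ are smooth functions of $(X,\ell,1/p,w,v)$, with uniformly bounded derivatives for small $(w,v)$. At $(w,v)=0$ we have $\Lambda=2c$ and $g(\Xi,\Xi)=0$. The part of $g(\Xi,\Xi)$ that is linear in $(w,v)$ is $2\lambda(aU+bp-q_s)$. Hence \eqref{eq:legendre} reads
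\begin{equation}\label{eq:normal}
J=\frac{q_s-aU-bp}c+\frac1\lambda\mathcal R(X,\ell,1/p,w,v),
\end{equation}
where $\mathcal R$ is smooth and vanishes to second order at $(w,v)=0$. In particular,
\begin{equation}\label{eq:wv}
\lambda J\lesssim m,\qquad|\p_\sigma(w,v)|\lesssim|w|+\lambda J+\zeta\lesssim m,\qquad|\nabla(w,v)|\lesssim\ell^{-1}mM.
\end{equation}

It follows that \eqref{eq:frame} and \eqref{eq:e} hold, with $\mu\lesssim m^{1/2}/p$. By \eqref{eq:sizes},
\begin{equation}\label{eq:speed}
|\beta|+|H|^{1/2}\lesssim p^{-1+\eta}.
\end{equation}
The faces of $Q_\sigma$ have speed $p^{-1/4}/4$, so Lemma~\ref{lem:identity} applies when $p_1$ is large.

\subsection{Pointwise estimates for $J$}

\begin{lemma}\label{lem:ODE}
We have $p^{\gamma-2\eta}\le J\le p^{\gamma+2\eta}$ and $|J_\sigma|\lesssim J$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:UJ}
|U|\lesssim J+p\qquad\text{in case (A)}.
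\end{equation}
By \eqref{eq:normal}, \eqref{eq:sizes}, and \eqref{eq:low},
\[
U_\sigma=-J=kU+O\bigl(\delta|U|+p+p^{\bar\gamma-1+5\eta}\bigr).
\]
If $k_0\ge1/2$, this gives \eqref{eq:UJ} directly, since $p^{\bar\gamma-1+5\eta}\le J+p$. If $k_0<1/2$, then $\bar\gamma=1$, and \eqref{eq:J0} gives $|U(\sigma_1)|\lesssim p_1$ for large $p_1$. Gronwall's inequality then yields $|U|\lesssim p$.

Next we differentiate \eqref{eq:legendre} in $\sigma$. From \eqref{eq:relations} and \eqref{eq:Theta},
\begin{equation}\label{eq:sigma}
\begin{gathered}
\Xi_\sigma=\lambda p^{-1}J_jE^j+O(\lambda J\zeta),\\
u_\sigma=-\lambda J(1+O(\zeta)),\qquad(\p u)_\sigma=\lambda p(\ho+O(\zeta)).
\end{gathered}
\end{equation}
Consequently,
\[
\lambda^{-1}\p_\sigma\bigl(g(\Xi,\Xi)\bigr)=2\Lambda\beta\cdot\nabla J-J\bigl(2a+O(|w|+\zeta)\bigr)+p\bigl(2b+O(|w|+\zeta)\bigr).
\]
The last term is absent in case (B). Both $\Lambda-2c$ and $\Lambda_\sigma$ are $O(|w|+\lambda J+\zeta)$. By \eqref{eq:boot} and \eqref{eq:speed}, we also have $|\beta\cdot\nabla J|\lesssim p^{-1+7\eta}J$. Using \eqref{eq:sizesA} and \eqref{eq:UJ} in case (A), we arrive at
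\begin{equation}\label{eq:ODE}
J_\sigma=(k+\mathfrak e)J-\frac bc\,p,\qquad|\mathfrak e|\lesssim\delta+p^{-1/2}.
\end{equation}
In case (A), we have more precisely
\begin{equation}\label{eq:error}
|\mathfrak e|\lesssim p^{-1/2}+\lambda\bigl(J+p+p^2/J\bigr).
\end{equation}

Take $\delta$ small and $p_1$ large, so that $|\mathfrak e|\le\eta/2$. Then $p^{\gamma+2\eta}$ is a supersolution of \eqref{eq:ODE}, which gives the upper bound. It remains to prove the lower bound and the inequality $|b|p\lesssim J$.

\smallskip
\noindent$\bullet$\ \textit{Case (R1).} The function $p^{k_0-\eta}$ is a subsolution.

\smallskip
\noindent$\bullet$\ \textit{Case (R2).} Both $p^{k_0-\eta}$ and $|b|p/(c(|k|+2))$ are subsolutions. By \eqref{eq:J0}, they lie below $J$ at $\sigma_1$ when $p_1$ is large.

\smallskip
\noindent$\bullet$\ \textit{Case (R3).} Here we are in case (A). As long as $J\ge p$, estimate \eqref{eq:error} and the identity $J=-U_\sigma$ give $\int_{\sigma_1}^\sigma|\mathfrak e|\lesssim p_1^{-1/2}+\delta$. We may assume that this integral is at most $\log2$. The function $f=J/p$ solves $f_\sigma=(k-1+\mathfrak e)f-b/c$. By \eqref{eq:J0}, we may choose $p_1$ so that $f(\sigma_1)\ge8+4b/(c(k-1))$. Variation of constants then gives
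\[
f(\sigma)\ge\tfrac14f(\sigma_1)(p/p_1)^{k-1}\ge2.
\]
Hence $J\ge p$ persists, and $J\ge\frac14p^{\gamma-\eta}\ge p^{\gamma-2\eta}$.
\end{proof}

\subsection{The high-order energy estimate}

For $N\ge10$ and $|\alpha|=N$, put $\phi_\alpha:=\nabla^\alpha\psi$ and $\cE:=\sum_{|\alpha|=N}\int_{Q_\sigma}e[\phi_\alpha]$. By \eqref{eq:e}, \eqref{eq:low}, and interpolation,
\begin{equation}\label{eq:HN}
\|(\psi,\psi_\sigma)\|_{H^N(Q_\sigma)}\le C'(\cE^{1/2}+p^{\bar\gamma}).
\end{equation}

\begin{lemma}\label{lem:top}
There is a constant $A\ge2\bar\gamma+1$, depending only on the equation and the data, with the following property. For each $N$, if $\delta$ is small in terms of $N$, $p_1$ is large, and $\eps$ is small, then $\cE\le C'p^A$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:F}, we write
\[
P\phi_\alpha=F_{\psi_j}\p_j\phi_\alpha+R_\alpha.
\]
We estimate $\mathcal N$, the first-order term, and $R_\alpha$ in turn.

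\smallskip
\noindent$\bullet$\ \textit{Spatial derivatives of the coefficients.}
The function $g(\Xi,\ell E^z)$ vanishes at $(w,v)=0$. By \eqref{eq:wv},
\[
|\nabla\beta^s|\lesssim p^{-1}(1+\ell^{-1}mM),\qquad|\nabla\beta^z|\lesssim p^{-1}\ell^{-2}mM.
\]
With \eqref{eq:frame}, this gives
\[
\mu|(\p_j\beta)\cdot\nabla\phi|\lesssim\bigl(\mu+p^{-1}\ell^{-2}mM\bigr)e[\phi]^{1/2}.
\]
We also have $|G^{ij}\xi_i|\lesssim\ell^{-1}\mu^2|\xi|_E$. Since $|\nabla J|\le Cp^{6\eta}J$,
\begin{equation}\label{eq:dG}
|(\nabla G^{ij})\xi_i|\lesssim\ell^{-2}\mu^2(p^{6\eta}+M)|\xi|_E\le C'p^{-1+8\eta}\mu|\xi|_E.
\end{equation}
By \eqref{eq:sizes}, the first, fourth, and fifth terms of $\mathcal N[\phi]$ are therefore at most $C'p^{-1/2}e[\phi]$.

\smallskip
\noindent$\bullet$\ \textit{Time derivatives of the coefficients.}
We have $p\Lambda\,\beta\cdot\xi=g(\Xi,\xi_jE^j)$. By \eqref{eq:sigma} and $\p_\sigma(q/t)=-J/(pt)$, its $\sigma$-derivative is bounded by
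\[
C\bigl(\lambda J+\ell^{-1}p^{-1+6\eta}\lambda J+\lambda p\bigr)|\xi|_E,
\]
where the term $\lambda p$ occurs only in case (A). By \eqref{eq:sizes} and \eqref{eq:sizesA}, the bracket is $O(\sqrt{\lambda J})=O(p\mu)$. Thus $|\beta_\sigma\cdot\nabla\phi|\lesssim e[\phi]^{1/2}$.

By Lemma~\ref{lem:ODE}, $DJ=O(J)$. Together with \eqref{eq:wv} and \eqref{eq:speed}, this gives, for large $p_1$,
\[
(DG^{ij})\phi_i\phi_j=\frac{\beta^s\p_s\lambda}{\lambda}G^{ij}\phi_i\phi_j+O(e[\phi]).
\]
The factor $\beta^s\p_s\lambda/\lambda$ lies in $[-C/(\ell p),0]$. By \eqref{eq:frame}, the first term is therefore at most $C(\ell p)^{-1}\lambda J(\beta\cdot\nabla\phi)^2\lesssim e[\phi]$. Altogether, $\mathcal N[\phi]\le Ce[\phi]$ for large $p_1$.

\smallskip
\noindent$\bullet$\ \textit{The first-order term.}
We have $F=-\psi_\sigma-g(\Xi,\Xi)/(\lambda p\Lambda)$, and $\psi_j$ enters in three ways. Its occurrence in $\Xi$ contributes $-2\beta\cdot\nabla\phi$ to $F_{\psi_j}\phi_j$.

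Its occurrence in the argument $\p u$ of $g$ contributes $O(\lambda|\nabla\phi|_E)$, by \eqref{eq:Theta}. This happens only in case (A), where $\lambda\lesssim\mu$ by \eqref{eq:sizesA}.

Finally, \eqref{eq:calF} and \eqref{eq:Theta} give $|\Lambda_{\psi_j}\phi_j|\lesssim\lambda(1+\ell^{-2}p^{-1})|\nabla\phi|_E$. The corresponding contribution is bounded by
\[
C\frac{\lambda J}p(1+\ell^{-2}p^{-1})|\nabla\phi|_E\lesssim\mu|\nabla\phi|_E.
\]
Hence $|F_{\psi_j}\phi_j|\lesssim e[\phi]^{1/2}$.

\smallskip
\noindent$\bullet$\ \textit{The remainder.}
We claim that
\begin{equation}\label{eq:Ralpha}
\Bigl(\sum_{|\alpha|=N}\|R_\alpha\|_{L^2}^2\Bigr)^{1/2}\le\bigl(C+C_N\delta+C'p^{-1/2}+o(1)\bigr)\cE^{1/2}+C'p^{\bar\gamma}.
\end{equation}
By \eqref{eq:normal}, $F=F^0+F^1$, where
\[
F^0=(k-1)\psi_\sigma-\frac{\psi_s+\psi_{\sigma s}}{cp}-\frac bc,\qquad F^1=\frac{\mathcal R}{\lambda p}.
\]
The contribution of $F^0$ to $R_\alpha$ consists of $(k-1)\p_\sigma\phi_\alpha$ and terms bounded in $L^2$ by
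\[
C'\bigl(1+\|\psi_\sigma\|_{H^{N-1}}+p^{-1}\|(\psi,\psi_\sigma)\|_{H^N}\bigr).
\]
By interpolation, $C'\|\psi_\sigma\|_{H^{N-1}}\le\cE^{1/2}+C'p^{\bar\gamma}$. So this contribution satisfies \eqref{eq:Ralpha}.

For $F^1$, divide $Q_\sigma$ into congruent cubes of side $d\in[\rho\ell,4\rho\ell]$. On one such cube $Q'$, the functions $\lambda,\kappa,m,\zeta,M$ vary by bounded factors. We freeze them at the center, without changing the notation. Put $\widetilde v=\kappa(1,Y)/\zeta$, and put $\widetilde w=\lambda(U,p)/m$ in case (A) and $\widetilde w=\lambda U/m$ in case (B).

Split $\mathcal R$ into its value at $v=0$ and the difference. Since $\mathcal R$ vanishes to second order and $\zeta\lesssim m$,
\[
F^1=\frac{m^2}{\lambda p}f_1(X,\widetilde w)+\frac{m\zeta}{\lambda p}f_2(X,\widetilde w,\widetilde v).
\]
The variation of $\lambda$ over $Q'$ is included in $f_1$ and $f_2$. After $Q'$ is rescaled to unit size, their derivatives up to order $N$ are bounded by $C_N$, by \eqref{eq:lambda}. The functions $\widetilde w,\widetilde v$ are bounded, and their first four derivatives are $O(M)$.

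Apply Lemma~\ref{lem:comp}(i) to $f_1$ and Lemma~\ref{lem:comp}(ii) to $f_2$, and scale back. We obtain
\begin{equation}\label{eq:expand}
\nabla^\alpha F^1=F^1_Y\nabla^\alpha Y+\sum_i\alpha_i\,\p_i(F_Y^1)\nabla^{\alpha-e_i}Y+S_\alpha,
\end{equation}
where $F^1_Y$ denotes differentiation through $v$ only. With norms in $L^2(Q')$,
\[
\begin{split}
\|S_\alpha\|\le C_N\Bigl(&(m+\zeta M^2)\|\nabla^N\psi_\sigma\|+\frac{mM^2}{p\ell^2d^2}\|\nabla^{N-2}Y\|+\frac{m^2M^2}{\lambda p\,d^N}|Q'|^{1/2}\Bigr).
\end{split}
\]
By \eqref{eq:sizes} and $m/\lambda\le\ell^{-2}p^{\bar\gamma+5\eta}$, the three coefficients are at most $\delta+o(1)$, $C'p^{-1+15\eta}$, and $C'p^{\bar\gamma}$, respectively. Summing over the cubes and using \eqref{eq:HN}, we see that $S_\alpha$ satisfies \eqref{eq:Ralpha}.

Consider the explicit terms in \eqref{eq:expand}. Those containing $\nabla^2\phi_\alpha$, $\nabla\p_\sigma\phi_\alpha$, or $\nabla\phi_\alpha$ with an undifferentiated coefficient belong to $P\phi_\alpha$ or to the first-order term. The terms $\alpha_l(\p_lG^{ij})\p_i\p_j\nabla^{\alpha-e_l}\psi$ are controlled by \eqref{eq:dG}. All other terms contain at most $N$ derivatives of $(\psi,\psi_\sigma)$, with coefficients bounded by $C_N\ell^{-3}mM/p\le C'p^{-1/2}$. This proves \eqref{eq:Ralpha}.

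\smallskip
\noindent$\bullet$\ \textit{Conclusion.}
Choose $\delta$, $p_1$, and $\eps$ so that $C_N\delta+C'p_1^{-1/2}+o(1)\le1$. Lemma~\ref{lem:identity} gives
\[
\cE'\le A\cE+C'p^{2\bar\gamma},
\]
with $A$ independent of $N$. By \eqref{eq:initial}, $\cE(\sigma_1)\le C'p_1^{2\bar\gamma}$. The claim follows from Gronwall's inequality.
\end{proof}

\subsection{Continuation and completion of the proof}

Apply Lemma~\ref{lem:comp}(i) to \eqref{eq:normal} on the same small cubes, at order $N-2$ and with argument $(w,v)/m$. With \eqref{eq:sizes}, \eqref{eq:HN}, and Lemma~\ref{lem:top}, this gives
\[
\|J\|_{H^{N-2}(Q_\sigma)}\le C'p^2(\cE^{1/2}+p^{\bar\gamma})\le C'p^{A+2}.
\]
We interpolate with Lemma~\ref{lem:ODE} and use the embedding $H^8\subset C^6$. The result is
\[
\|J\|_{C^6(Q_\sigma)}\le C'p^{\gamma+2\eta+8(A+2+|\gamma|)/(N-2)}.
\]
Fix $N$ so that $8(A+2+|\gamma|)/(N-2)\le\eta/2$, using the uniform bound for $|\gamma|$. Then fix $\delta$ as required above. For large $p_1$, we obtain $\|J\|_{C^6}\le\frac12p^{\gamma+3\eta}$.

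Lemma~\ref{lem:ODE} improves the lower bound for $J$, and $|q|/t\lesssim\zeta=o(1)$. Thus all the bounds in \eqref{eq:boot} are strictly improved. By the continuation principle, $\psi$ is defined and satisfies them for all $\sigma\ge\sigma_1$.

Now fix $\eps$ and let $p\to\infty$ at $X=X_0$. In case (A), this contradicts $\lambda p\lesssim\delta$. In case (B) with $\gamma>0$, it contradicts $\lambda\lesssim p^{-\gamma+3\eta}$. In case (B) with $\gamma<0$, the function $U_q=p$ is unbounded on the compact set $\{X=X_0,\ |q|\le t/2\}$, which contradicts the smoothness of $u$. This proves Proposition~\ref{prop:riccati}. \qed

\appendix

\section{Estimates for composite functions}\label{app:comp}

Part (i) below is Moser's inequality. In part (ii), the point is that the power of $M$ does not depend on $N$.

\begin{lemma}\label{lem:comp}
Let $N\ge7$ and $|\alpha|=N$. Let $w,v$ be smooth vector-valued functions on the unit cube, bounded by $C_0$. Suppose that the derivatives of $f(X,w,v)$ up to order $N$ are bounded by $C_0$ for $|w|,|v|\le C_0$. The following hold in $L^2$, with $C$ depending on $N$ and $C_0$.
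\begin{enumerate}[(i)]
\item If $f$ does not depend on $v$, then $\|\nabla^\alpha f\|\le C(1+\|\nabla^Nw\|)$.
\item If the first four derivatives of $w,v$ are bounded by $M\ge1$, then
\[
\Bigl\|\nabla^\alpha f-f_v\nabla^\alpha v-\sum_i\alpha_i\,\p_i(f_v)\nabla^{\alpha-e_i}v\Bigr\|\le CM^2\bigl(1+\|\nabla^Nw\|+\|\nabla^{N-2}v\|\bigr).
\]
\end{enumerate}
Here $\nabla$ and $\p_i$ denote total derivatives.
\end{lemma}

\begin{proof}
By the chain rule, $\nabla^\alpha f$ is a sum of bounded multiples of products of derivatives of $\mathbf y=(w,v)$. The orders $1\le j_1\le j_2\le\cdots$ in each product have sum at most $N$. Part (i) follows from H\"older's inequality and the Gagliardo--Nirenberg inequality $\|\nabla^jw\|_{L^{2N/j}}\le C\|w\|_{H^N}^{j/N}$.

In (ii), the subtracted terms are exactly those containing a derivative of $v$ of order at least $N-1$. A term containing a derivative of $w$ of order at least $N-1$ is bounded by $CM\|w\|_{H^N}$. In all other terms, the orders are at most $N-2$.

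Put $\mathcal Y=1+\|\mathbf y\|_{H^{N-2}}$. The Gagliardo--Nirenberg inequalities give
\[
\begin{aligned}
\|\nabla^j\mathbf y\|_{L^{2/\vartheta}}&\le C\mathcal Y^{\vartheta}&&\text{for }\vartheta=\frac j{N-2},\\
\|\nabla^j\mathbf y\|_{L^{2/\vartheta}}&\le CM\mathcal Y^{\vartheta}&&\text{for }\vartheta=\frac{(j-4)_+}{N-6}.
\end{aligned}
\]
Passing from the first inequality to the second lowers $\vartheta$ by $1/(N-2)$ if $j=1$, and by at least $2/(N-2)$ if $2\le j\le N/2$.

For a product with at least three factors, use the second inequality on the two factors of lowest order. For a product with two factors, use it on the factor of lower order. Use the first inequality on all other factors. In each case the exponents $\vartheta$ have sum at most $1$. H\"older's inequality therefore bounds the product by $CM^2\mathcal Y$, and (ii) follows.
\end{proof}

\end{document}
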